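# Cubulating free-by-cyclic groups without hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a free-by-cyclic group is virtually compact special if and only if its maximal polynomially growing sub-mapping tori are. Every free-by-cyclic group that is hyperbolic relative to virtually abelian subgroups acts freely and cocompactly on a CAT(0) cube complex. The main tool is a converse to the malnormal special quotient theorem for arbitrary relatively hyperbolic groups.

## 1. Introduction

A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. It is *specially cubulated* if, for some such action, a finite-index subgroup acts freely with special quotient. It is *virtually compact special* (VCS) if a finite-index subgroup is specially cubulated. A proper action of a torsion-free group is free. Throughout, F is a free group of finite rank.

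### Previous results

Hagen and Wise cubulated hyperbolic groups F⋊_φℤ, first for irreducible φ [HW16] and then in general [HW15]. Dahmani, Krishna and Mutanguha extended this to hyperbolic groups H⋊ℤ with H hyperbolic [DKM]. A recent preprint of OpenAI treats all hyperbolic ascending HNN extensions of F [OAI]. Each of these theorems assumes that the mapping torus is hyperbolic.

Without hyperbolicity, and apart from 3-manifold groups, less is known. There are improper cubulations for relatively irreducible, relatively atoroidal automorphisms [DK], free actions for some polynomially growing automorphisms [HW25], and a characterization of hierarchical hyperbolicity [BGGH]. Some hypothesis is necessary, since Gersten's polynomially growing example is not CAT(0) [Ge].

Hagen and Wise conjectured that if F⋊ℤ is hyperbolic relative to virtually abelian subgroups, then it acts freely on a locally finite, finite-dimensional CAT(0) cube complex [HW16, Introduction]. Munro and Petyt asked whether such groups are cocompactly cubulated [MP].

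### New results

Every group G = F⋊_φℤ is hyperbolic relative to the mapping tori P_i = A_i⋊ℤ of the maximal polynomially growing subgroups A_i = P_i∩F, which are finitely generated (Gautero–Lustig; see [DL, Gh]). Call the P_i the *polynomial parts* of G. There are none exactly when G is hyperbolic.

**Theorem A.** *Let φ be any automorphism of F. Then F⋊_φℤ is specially cubulated if and only if all its polynomial parts are. It is VCS if and only if all its polynomial parts are.*

**Corollary.** *Suppose that G = F⋊_φℤ is hyperbolic relative to virtually abelian subgroups, or that every polynomial part has monodromy of finite order in Out(A_i). Then G acts freely and cocompactly on a CAT(0) cube complex and is VCS. In particular G is CAT(0) and linear over ℤ.*

*For any hyperbolic group H, a group H⋊ℤ that is hyperbolic relative to virtually abelian subgroups is VCS.*

This proves the Hagen–Wise conjecture, with cocompactness added, and answers the question of Munro and Petyt. Theorem A reduces the problem to polynomial growth. We do not classify that case, and we do not treat non-surjective endomorphisms.

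Both results follow from a general theorem.

**Theorem B.** *Let the finitely generated group G be hyperbolic relative to P₁,…,P_m. There is a finite set Ξ ⊂ G∖{1} with the following property. Suppose that G/⟨⟨N₁,…,N_m⟩⟩ is cubulated for one choice of finite-index normal subgroups N_i ◁ P_i missing Ξ. If all the P_i are specially cubulated, then so is G. If they are all VCS, then so is G.*

Conversely, if G is VCS, then so are the P_i [SW], and such quotients exist [Wi, Ei]. The closest earlier result I know is the filling criterion of [OAI]. It assumes that G is hyperbolic, coherent, locally indicable, L²-acyclic and of cohomological dimension at most two, and it proceeds through virtual fibering.

The proof lifts convex hulls from a Dehn filling. Hulls are quasiconvex with a constant independent of the filling, so their lifts are quasiconvex. The main step, Proposition 4, extends each hyperplane of a peripheral subgroup to a wall of G. Its use of separability to join convex sets is in the spirit of the combination theorems of Gitik and Baker–Cooper.

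## 2. Quoted results

A *cocycle* is the set ∂u of edges of a Cayley graph along which a function u: G → ℤ/2 changes value. Equivalently, it is a set of edges meeting every loop evenly. Write V(E) for the set of endpoints of a set E of edges. A nonempty cocycle is a *wall*, and it divides G into two sides. A set is *K-finite* if it is K-invariant with finitely many orbits.

An invariant family of walls, with each edge in finitely many, has a dual CAT(0) cube complex [Sa]. The distance in it between two group elements is the number of walls separating them. The action is cocompact if there are finitely many orbits of finite pairwise crossing families.

**(T1)** A hyperbolic group is cubulated if and only if it is VCS. It is then specially cubulated, and its quasiconvex subgroups and their double cosets are separable [Ag, Wi, HaW, Min].

**(T2)** For a special cubulation, subgroups acting cocompactly on convex subcomplexes are separable, as are products of two such subgroups [HaW; Re, Appendix]. Conversely, a proper cocompact action of a virtually torsion-free group is virtually special if hyperplane stabilizers and products of two of them are separable [HaW].

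**(T3)** In a cubulated relatively hyperbolic group, each peripheral subgroup acts cocompactly on a convex subcomplex [SW]. If these actions are virtually special, then so is the whole action [Re, Theorem 1.2].

**(T4)** Take finitely many orbits of walls in a hyperbolic group, each wall being K-finite for some quasiconvex K. The action on the dual complex is cocompact [Sa] and has quasiconvex cell stabilizers. If these are virtually free, the group is cubulated [GM23, Theorems A and D].

**(T5)** Let a cubulated hyperbolic group be hyperbolic relative to Q₁,…,Q_m. There are finite-index subgroups Q̇_i ≤ Q_i such that killing any finite-index normal subgroups of the Q_i contained in the Q̇_i gives a cubulated hyperbolic group [Wi].

**(T6)** If H and H⋊ℤ are hyperbolic, then H⋊ℤ is cubulated [DKM].

Result (T6) is used only in §6. Its published proof rests on an adaptation of the wall construction of [HW16]. I could not verify one step of that construction: the ladder-overlap bound for the two slopes at a single primary bust, which appear to meet a common knockout. The appendix therefore proves (T6) without that construction. A reader who accepts (T6) can skip it.

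## 3. Lifting from a filling

In §§3–5, G is as in Theorem B and the P_i are VCS. We may assume that m ≥ 1 and that the P_i are infinite. Fix a finite presentation of G whose generators include generators of each P_i. Let r₀ bound the lengths of its relators.

Let (X,d) be the cusped space [GM08]. It is the Cayley graph with a combinatorial horoball B attached to each coset S_B = gP_i. The *horosphere* S_B is part of B and has its own word metric d_B. The elements of G are the vertices of depth zero. On G, the metric d and the word metric bound each other.

A *filling* is a quotient Ḡ = G/N, where N = ⟨⟨N₁,…,N_m⟩⟩ and N_i ◁ P_i. Put X̄ = N\X, and write q for both quotient maps. "Sufficiently deep" means that the N_i miss a suitable finite subset of G∖{1}. There is δ ≥ 1 such that the following hold for all sufficiently deep fillings [Os, GM08; Ag, Appendix]:

- P̄_i = P_i/N_i embeds in Ḡ, and Ḡ is hyperbolic relative to the P̄_i.
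- X and X̄ are δ-hyperbolic, and X̄ is the cusped space of Ḡ up to loops and multiple edges.
- N misses any prescribed finite subset of G∖{1}.
- N is a free product of conjugates of the N_i, one for each horoball of X̄ [Su].

In §§3–5 the N_i have finite index, so Ḡ is hyperbolic and quasi-isometrically embedded in X̄. A constant is *uniform* if it depends only on X, δ and r₀, and not on the filling.

### Projections and hulls

For a group element x, let π_B(x) be a nearest point of S_B, chosen equivariantly. Distances between projections are measured in d_B. An *excursion* of a geodesic is a subsegment with endpoints on a horosphere and interior at positive depth.

A geodesic from x to π_B(x), followed by a vertical ray, is a geodesic ray to the point at infinity of B. Thin triangles therefore give the following standard facts, in X and in X̄, with a uniform constant c.

**(P1)** Two nearest points to x in S_B are within c. Adjacent elements have projections within c. Every horosphere other than S_B projects to a set of diameter at most c.

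**(P2)** Let γ be a geodesic between group elements. Either the group elements on γ project to a set of diameter at most c, or γ has an excursion [a,b] in B such that those up to a project within c of a, and those from b onward project within c of b.

**(P3)** On S_B, the metrics d and d_B bound each other uniformly. So do the length of an excursion [a,b], its depth, and d_B(a,b).

Since N can be made to miss any finite set, we also get the following, using (P3) for the last clause.

**(D)** Given R, for sufficiently deep fillings q is isometric on each R-ball centred at depth at most R, and distinct horoballs meeting such a ball have distinct images.

For nonempty S ⊂ Ḡ, let hull(S) be the union of all horoballs meeting a geodesic with endpoints in S. There is a uniform k such that every hull, and every union of two intersecting hulls, is k-quasiconvex. If S is K-finite for a quasiconvex K ≤ Ḡ, then so is hull(S)∩Ḡ, because the horospheres of X̄ are finite.

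**Lemma 1.** *There are uniform constants k′ and R > max(r₀, 2k′+1) such that the following holds for sufficiently deep fillings. Let Y ⊂ X̄ be a union of horoballs. Suppose that every geodesic of length at most R with endpoints in Y lies in the k-neighbourhood 𝒩_k(Y). Define a* lift *of Y to be the intersection of q⁻¹Y with a component of 𝒩_k(q⁻¹Y). Then each lift is a k′-quasiconvex union of horoballs, and distinct lifts are more than R apart.*

*Proof.* Consider a geodesic of length at most R with endpoints in q⁻¹Y. If it starts at depth greater than R, it stays in one horoball of q⁻¹Y. Otherwise it projects to a geodesic, by (D). In both cases it lies in 𝒩_k(q⁻¹Y) = q⁻¹𝒩_k(Y). This proves the last assertion.

It also shows that two points of a component Z at distance s ≤ R−2k are joined in Z by a path of length at most s+4k. So intrinsic geodesics of Z are (R−2k)-local (1,4k)-quasigeodesics in X. For R large in terms of δ and k, they are quasigeodesics with constants depending only on δ and k. The Morse lemma gives k′. ∎

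Let Ξ be a finite set that ensures Lemma 1 and the filling properties listed above.

### Lifted hyperplanes

Suppose that Ḡ acts properly and cocompactly on a CAT(0) cube complex C̄. Through an orbit map, a hyperplane 𝔥 gives a cocycle Ē. We ignore it if it is empty. It is Stab(𝔥)-finite, and Stab(𝔥) is quasiconvex.

Put Y = hull(V(Ē)). For each lift Ỹ, the edges of q⁻¹Ē lying in Ỹ form a wall E, since no relator meets two lifts. Call E a *lifted hyperplane*.

The stabilizer K of Ỹ in q⁻¹(Stab 𝔥) preserves E, and Ỹ∩G is K-finite. Since Y is connected, N permutes the lifts transitively. So there are finitely many orbits of lifted hyperplanes. If 𝔥 separates q(g) from q(h), then by parity one of its lifts separates g from h.

**Lemma 2.** *If a filling Ḡ missing Ξ is cubulated, then so is every filling Ḡ′ along finite-index subgroups N_i′ ≤ N_i.*

*Proof.* Lemma 1 and the construction above apply with X replaced by the cusped space of Ḡ′. The additional relators cause no difficulty: they are loops in horospheres, and a horosphere containing an edge of q⁻¹Ē lies in a single lift. We obtain walls in Ḡ′ as in (T4).

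A cell stabilizer of the dual complex has bounded orbits in C̄, so it has finite image in Ḡ. The kernel of Ḡ′ → Ḡ is a free product of copies of the finite groups N_i/N_i′. Cell stabilizers are finitely generated, hence virtually free. Apply (T4). ∎

Under the hypothesis of Theorem B we can therefore choose cubulated fillings that are arbitrarily deep and have N_i inside any prescribed finite-index subgroup of P_i.

## 4. Two families of walls

Assume now that each P_i is specially cubulated by a complex C_i. Through an orbit map, a hyperplane of C_i gives a cocycle in the Cayley graph of P_i. If this cocycle is nonempty, call its set of endpoints a *sheet*. A sheet is at bounded Hausdorff distance from its hyperplane, so it is coarsely connected. Translation defines sheets in every horosphere.

A wall E in G is *tame* if there are a subgroup K preserving E, a K-finite set W ⊂ G containing V(E), and a number r, such that:

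**(W1)** Every group element on an X-geodesic with endpoints in W is within r of W.

**(W2)** For each horoball B, either π_B(W) has diameter at most r, or both π_B(W) and W∩S_B are within Hausdorff distance r of one set, which is S_B or a sheet.

We call W the *carrier* of E.

Lifted hyperplanes are tame, with W = Ỹ∩G. Quasiconvexity gives (W1). If π_B(W) is large, a geodesic between points of W enters B deeper than k′, so B ⊂ Ỹ. This gives (W2).

Let γ be a geodesic between group elements, and let [a,b] be a subsegment with a,b ∈ G. A wall *cuts γ at [a,b]* if the group elements of γ up to a lie on one side and those from b onward lie on the other.

**Lemma 3.** *For each D there are a number ℓ and finitely many orbits of tame walls with the following property. If [a,b] ⊂ γ has length at least ℓ and depth at most D, then one of these walls cuts γ at [a,b].*

*Proof.* Choose a cubulated filling so deep that geodesics of depth at most D project to 10δ-local geodesics. Then d(qa,qb) tends to infinity with the length of [a,b]. So does the number of hyperplanes of C̄ separating qa from qb.

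Only boundedly many of the associated hulls come within k′ of qa or qb. Hence, for large ℓ, some lifted hyperplane E separates a from b while its lift Ỹ is more than k′ from both.

Any horoball meeting V(E) lies in Ỹ. So a path in X between group elements that avoids Ỹ has both ends on the same side of E. Thus [a,b] meets Ỹ. By k′-quasiconvexity, the rest of γ does not. ∎

**Proposition 4.** *Let 𝔥 be a hyperplane of C_i with sheet Σ ⊂ P = P_i, and let B be the horoball over P. There is a tame wall that induces the same partition of P as 𝔥, and whose carrier projects under π_B into a bounded neighbourhood of Σ.*

*Proof.* Fix a number ρ much larger than all the uniform constants below. None of them depends on ρ.

Since Stab(𝔥) is separable, there is a finite-index subgroup P′ ≥ Stab(𝔥) of P such that the sheets of distinct P′-translates of 𝔥 are more than ρ apart. The union of their cocycles is ∂v for some v: P → ℤ/2. The function v is invariant under a subgroup of index at most two in P′.

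Choose a sufficiently deep cubulated filling with N_i in that subgroup. Then v descends to v̄: P̄ → ℤ/2. Write

B̄ = q(B), π = π_B̄, Σ̄ = V(∂v̄) = q(P′Σ), α = v̄∘π: Ḡ → ℤ/2.

By (P1), V(∂α) projects within c of Σ̄.

**Step 1: covering ∂α by finitely many hulls.** Each ξ ∈ ∂Ḡ has a neighbourhood whose group elements lie in a halfspace U of C̄ that is arbitrarily far from 1. Indeed, a ray to ξ crosses infinitely many hyperplanes, and these leave every bounded set. Only finitely many of them contain ξ in their limit set, since each of those stays within a fixed distance of a tail of the ray.

Regard U as a subset of Ḡ. If U is far enough from 1, then geodesics between its points avoid B̄. So U∩P̄ = ∅ and π(U) has diameter at most c.

By compactness, finitely many such halfspaces U₁,…,U_n cover a neighbourhood of the limit set of V(∂α), and each meets V(∂α). Let 𝔥_j be the hyperplane bounding U_j. The set Φ of edges of ∂α with both ends outside ⋃U_j is finite and contains ∂v̄.

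Fix o ∈ Σ̄ and put

S₀ = V(Φ), K₀ = 1, S_j = V(∂1_{U_j}) ∪ K_j o (j ≥ 1),

where K_j has finite index in Stab(𝔥_j). The set V(∂1_{U_j}) projects within 3c of Σ̄. The orbit Stab(𝔥_j)o lies at bounded distance from this set, so by (P2) all but finitely many of its points project within 4c of Σ̄. By residual finiteness, we can choose K_j so that all of S_j does.

Let Y_j = hull(S_j) for 0 ≤ j ≤ n. By (P1) and (P2):

(1) Y_j contains B̄, and every other horosphere of Y_j projects within 7c of Σ̄.

**Step 2: joining the hulls.** The set of g with d(gY_j,B̄) ≤ R is a finite union of cosets xK_j. The set of g with d(Y_j,gY_l) ≤ R is a finite union of double cosets K_j x K_l. By (T1), there is a finite-index subgroup G₁ ≤ Ḡ such that, for g ∈ G₁:

(2) If d(gY_j,B̄) ≤ R, then g ∈ K_j.

(3) If d(Y_j,gY_l) ≤ R, then g ∈ K_jK_l.

Taking j = 0 in (2) gives G₁∩P̄ = 1. In (3), write g = k_jk_l. Then both Y_j and gY_l contain k_jB̄. Thus any two G₁-translates of our hulls that come within R of each other intersect, so their union is k-quasiconvex. Therefore

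Y = G₁(Y₀ ∪ … ∪ Y_n)

satisfies the hypothesis of Lemma 1.

**Step 3: a periodic replacement for α.** Let Ω ⊂ Ḡ be the set of elements not separated from 1 by any G₁-translate of any 𝔥_j. It misses every U_j, and by (2) it contains P̄. Its distinct G₁-translates are disjoint. Its stabilizer Γ in G₁ acts cocompactly on the corresponding convex subcomplex of C̄, so Γ is quasiconvex.

For x ∈ Ω define

f(x) = Σ_{g∈Γ} (α(gx) − α(g)) ∈ ℤ/2.

The sum is finite. Otherwise Γ ⊂ Ω would accumulate on the limit set of V(∂α), which has a neighbourhood covered by the U_j.

For g ∈ Γ we have f(gx) = f(x)+f(g). So f is invariant under a subgroup Γ₀ of index at most two in Γ. If f changes along an edge with both ends in Ω, that edge lies in ΓΦ. By (2), only g = 1 contributes along edges of P̄, so f−v̄ is constant on P̄.

By separability, choose G₂ ≤ G₁ of finite index with G₂∩Γ = Γ₀. Extend f to a G₂-invariant function u on Ḡ that vanishes outside G₂Ω. An edge of ∂u either lies in G₁Φ or crosses a G₁-translate of some 𝔥_j. Hence:

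(4) V(∂u) ⊂ G₁(S₀ ∪ … ∪ S_n), and ∂u restricts to ∂v̄ on P̄.

**Step 4: tiles.** Let Ỹ be the lift of Y containing B. The edges of q⁻¹(∂u) in Ỹ form a cocycle E₀. On P it contains the cocycles of all P′-translates of 𝔥. It remains to isolate one of them.

Call the q⁻¹(G₁)-translates of B *marked*, and likewise the q⁻¹(G₁)-translates of the sheets pΣ with p ∈ P′. The stabilizer of B in q⁻¹(G₁) is N_i. So distinct marked sheets in one horosphere are more than ρ apart.

A *tile* is either the horosphere of an unmarked horoball of Ỹ, or the 7c-neighbourhood of a marked sheet within a marked horosphere of Ỹ. By (4), (2) and Step 1, every point of V(E₀) lies in a tile.

*Claim.* For each tile T and each marked B′ ⊂ Ỹ, the set π_{B′}(T) is uniformly close to a single marked sheet, which we denote σ_{B′}(T).

This is clear for a tile belonging to B′. Otherwise translate so that B′ = B, and let T belong to a horoball B″ ≠ B. Take a shortest path to B from a deep point of B″, and let p ∈ P be its endpoint. By (P1), π_B(T) is within 2c of p.

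The point of this path at distance k′+1 from B is within k′ of Ỹ. So some horoball B‴ ≠ B of Ỹ has a point w on its horosphere with d(w,p) ≤ 2k′+1. By (D) and (2), q(B‴) is a horoball of some Y_j other than B̄. By (1), π(qw) is within 7c of Σ̄. By (P3), qp is uniformly close to Σ̄. Hence p is uniformly close to P′Σ, which proves the claim.

**Step 5: selecting the wall.** Call tiles T and T′ equivalent if σ_{B′}(T) = σ_{B′}(T′) for every marked B′ ⊂ Ỹ. Let T₀ be the tile around Σ, and let W be the union of the tiles equivalent to T₀.

Since ρ is large, (P1) shows that tiles within word distance r₀ are equivalent. So the edges of E₀ with endpoints in W form a cocycle E. The set π_B(W) is uniformly close to Σ, and E restricts on P to the cocycle of 𝔥.

The stabilizer of Ỹ in q⁻¹(G₂) preserves E₀ and has finitely many orbits on Ỹ∩G. It permutes the unions of the equivalence classes, which are disjoint. So the subgroup K preserving W also preserves E, and W is K-finite.

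To check (W1), let z ∈ G lie on a geodesic between points of W. By (P2), π_{B′}(z) is uniformly close to σ_{B′}(T₀) for every marked B′ ⊂ Ỹ. Since ρ is large, it follows that:

(5) Every tile uniformly close to z lies in W.

Now z is within k′ of a horosphere S_{B′} of Ỹ. If B′ is unmarked, this horosphere is a tile. If B′ is marked, then z is uniformly close to π_{B′}(z), and hence to the tile around σ_{B′}(T₀). So (5) gives (W1).

To check (W2), suppose that π_{B′}(W) is large. A geodesic between points of W then has an excursion in B′ deeper than k′, so B′ ⊂ Ỹ. Apply (5) to the first point of this excursion. If B′ is unmarked, we get S_{B′} ⊂ W. If B′ is marked, we get σ_{B′}(T₀) ⊂ W, while π_{B′}(W) is uniformly close to this sheet by the claim. ∎

## 5. Proof of Theorem B

Suppose first that the P_i are specially cubulated.

### Properness

Apply Proposition 4 to one hyperplane in each orbit of hyperplanes that have sheets, and take all G-translates of the resulting walls.

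Consider such a wall, with horoball B, sheet Σ and carrier W. If π_B(x) is far from Σ, then x and π_B(x) lie on the same side of the wall. Indeed, by (P1) and (P2), the group elements on a geodesic from x to π_B(x), and the horospheres of its excursions, project near π_B(x). They therefore miss W.

Let [a,b] be a long excursion in B of a geodesic γ. The number of hyperplanes of the peripheral cube complex that separate a from b tends to infinity with d_B(a,b). Only boundedly many have sheets near a or b, and only boundedly many induce any given partition. By (P2), the walls extending the others cut γ at [a,b]. So the number of walls cutting γ at an excursion tends to infinity with the length of the excursion.

Choose D so that every excursion deeper than D is cut. Add the walls given by Lemma 3 for this D, and call the resulting family 𝒲.

Walls that cut γ at non-overlapping subsegments are distinct, and they separate the endpoints of γ. Suppose that at most n walls separate these endpoints. Then γ has at most n excursions deeper than D, each of bounded length. The remaining segments have bounded length by Lemma 3. So the length of γ is bounded in terms of n. Since X is locally finite, G acts metrically properly on the cube complex C dual to 𝒲.

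### Cocompactness

For a tame wall E, the group K has finite index in Stab(E). Replacing W by Stab(E)W, we may assume that K = Stab(E) and that carriers are assigned equivariantly. Only finitely many walls of 𝒲 have carriers meeting a given finite set. It therefore suffices to show that the carriers of any finite pairwise crossing family all meet a ball of bounded radius. Bounds may now depend on 𝒲.

Each carrier W is coarsely connected in the word metric. To see this, follow a geodesic between two of its points, using (W1) at group elements and (W2) along long excursions. The same argument shows that the union Ŵ of the vertical rays starting in W is quasiconvex in X.

Two walls contained in disjoint connected subgraphs of the Cayley graph cannot cross. So the carriers in a pairwise crossing family are pairwise boundedly close. By the coarse Helly property of quasiconvex sets in a hyperbolic space, some x ∈ X is within a bounded distance κ of every Ŵ. (Take the set farthest from a basepoint, and its point nearest to that basepoint.)

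If x has depth at most κ, it is boundedly close to every W, and we are done. Otherwise x lies deep in a horoball B, and every W meets S_B.

By (W2), each W∩S_B is then boundedly Hausdorff close to π_B(W). In the peripheral cube complex it is boundedly Hausdorff close to a vertex, a hyperplane, or the whole complex. By (P1), these sets are pairwise boundedly close. Suitable bounded cubical neighbourhoods of the corresponding convex sets are convex and pairwise intersect. By Helly's property for CAT(0) cube complexes they have a common vertex, and this vertex is boundedly close to every W. So the action on C is cocompact.

### Specialness

By (T3), P = P_i acts cocompactly on a convex subcomplex of C. The hyperplane stabilizers of this action have the form P∩K.

The group P∩K preserves π_B(W), where S_B = P, and it has finitely many orbits on W∩P. By (W2), it is finite, of finite index in P, or commensurable with a hyperplane stabilizer of C_i. In each case it has a finite-index subgroup that acts cocompactly on a convex subcomplex of C_i.

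By (T2), these groups and their pairwise products are separable in P. So P acts virtually specially on its convex subcomplex of C. By (T3), G is specially cubulated.

### The virtual statement

Suppose only that the P_i are VCS. By Lemma 2, choose a deep cubulated filling in which each N_i is specially cubulated. Let G′ be the preimage of a torsion-free normal subgroup of finite index in Ḡ.

The peripheral subgroups of G′ are conjugates of the N_i. Fillings of G along smaller kernels restrict to arbitrarily deep cubulated fillings of G′. By the case already proved, G′ is specially cubulated. ∎

## 6. Mapping tori

**Proposition 5.** *Let H be hyperbolic, and let G = H⋊ℤ be hyperbolic relative to P₁,…,P_m. Suppose that no P_i lies in H and that each A_i = P_i∩H is quasiconvex in H. If the P_i are specially cubulated, or VCS, then so is G.*

*Proof.* The subgroups gA_ig⁻¹, indexed by the cosets gP_i, form an almost malnormal quasiconvex family in H. There are finitely many H-orbits, since HP_i has finite index in G. By Bowditch's criterion, H is hyperbolic relative to representatives of these orbits.

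Each A_i is finitely generated and residually finite. Choose characteristic finite-index subgroups M_i ≤ A_i that miss Ξ and are sufficiently deep for both peripheral structures. Let M be their normal closure in G.

Then H/M is hyperbolic relative to finite groups, and G/M = (H/M)⋊ℤ is hyperbolic relative to the virtually cyclic groups P_i/M_i. Both groups are therefore hyperbolic, and G/M is cubulated by (T6).

Apply (T5) to G/M, choosing the kernels to miss the images of Ξ∩P_i. The result is a cubulated filling of G along finite-index subgroups missing Ξ. Theorem B applies. ∎

*Proof of Theorem A.* Finitely generated subgroups of F are quasiconvex, so Proposition 5 gives both "if" statements. For the converses, apply the first part of (T3) to G or to a finite-index subgroup. A complex admitting a local isometry to a special complex is special. ∎

*Proof of the Corollary.* Suppose that H⋊ℤ is hyperbolic relative to virtually abelian subgroups, and discard the virtually cyclic ones. Each remaining P_i is virtually ℤ² and meets H in a virtually cyclic subgroup. So Proposition 5 shows that H⋊ℤ is VCS. If H is free, then each P_i is ℤ² or the Klein bottle group, and both are specially cubulated.

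If the monodromy of a polynomial part has finite order, it is realized by an automorphism of a finite graph (Culler, Khramtsov, Zimmermann). The mapping torus of this graph automorphism is a square complex finitely covered by a product of graphs. So the polynomial part is specially cubulated, and Theorem A applies. Finally, F⋊ℤ is torsion-free, so its action is free. ∎

## Appendix. An independent proof of (T6)

We first show that a hyperbolic group G = F⋊⟨t⟩, with F nonabelian, is cubulated. The cut-and-paste idea comes from Cooper–Long–Reid [CLR] and Hagen–Wise. The use of finite covers follows work of Masters and Dufour on surfaces.

### A1. Leaves

Let χ: G → ℤ be the height, and use a basis of F together with t as generators. The trees T_n = χ⁻¹(n) all have boundary ∂F. An oriented edge of T_n points to a clopen subset of ∂F. The group G acts freely and transitively on the oriented edges with a given letter.

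A *line* is a pair of distinct points of ∂F. Its *ladder* is the union of its realizations in the trees T_n. By [Mit], the inclusion F → G extends continuously to an equivariant map ι: ∂F → ∂G, and ladders are uniformly coarse Lipschitz retracts of G. By bounded cancellation, each point of a ladder lies on a *section*: a sequence in the ladder with one point in each T_n and uniformly bounded steps. Sections are uniform quasigeodesics.

A *leaf* is a line whose two ends have the same image z under ι. Quasigeodesics in its ladder that join points approaching the two ends converge to z, and they pass near any given section. So z is an endpoint of every section.

Call the leaf *expanding* if z is the lower endpoint, and *contracting* otherwise. Asymptotic rays have boundedly different heights, so this does not depend on the section. The two classes of leaves are disjoint and G-invariant. They are closed, by taking limits of sections.

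Sections of an expanding leaf converge uniformly downward. So there are D₀ and n₁ such that two sections within tree distance 2D₀ at one height are within D₀ after descending n₁ levels. By subdivision, descending n₁ levels takes tree distance s to at most s/2+D₀. The symmetric statement holds for contracting leaves. For large n₀ we obtain:

**(a)** No segment of length n₀ is both expanding and contracting. This follows from compactness.

**(b)** The number of words of length n occurring in leaves is polynomially bounded. Indeed, these words have length O(log n) in G.

**(c)** For every M there is L such that all lines containing a given expanding segment of length n₀ in T_n share a segment of length M in T_{n+L}. The same holds for contracting segments and T_{n−L}. Indeed, by bounded cancellation, a shared leaf segment of length s yields one of length at least 2s−const after n₁ levels.

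Put Δ = 10n₀. Take M large in terms of n₀ and the rank of F, and take L from (c). Call edges of T_L *upper* and edges of T_{−L} *lower*.

For such an edge x, choose F-equivariantly a minimal finite subtree J(x) ⊂ T₀ such that every edge pointing away from J(x) points into a single side of x. Every line crossing x meets J(x). By minimality, each side of an edge of J(x) meets both sides of x.

**(d)** If x is upper, then J(x) contains no expanding segment of length n₀. Otherwise (c) would give an edge of T_L each of whose sides meets both sides of x, which is impossible in a tree. Likewise, if x is lower, then J(x) contains no contracting segment of length n₀.

### A2. A finite graph

Choose one upper and one lower edge for each basis letter.

Let x be a chosen lower edge. For each expanding segment σ ⊂ T_{−L} of length n₀ beginning with x, in either orientation, choose an expanding leaf containing σ. Let R_σ ⊂ T₀ be its forward ray from the point where it leaves J(x).

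Every edge of the shared segment in (c) points into one side of x. So all but at most one of these edges lie on R_σ. Hence every line containing σ contains the first M−1 edges of R_σ.

The number of rays is bounded independently of L. So we can choose a ≥ Δ, with a+n₀ < M, such that no two rays at x diverge at a distance in [a−Δ, a+n₀]. The segments R_σ[a,a+n₀] are then equal or at least Δ apart. Call the distinct ones *outgoing at x*. Do the same at each chosen upper edge, using contracting leaves.

For each outgoing segment τ at a lower edge, (c) offers M upper edges crossed by all lines containing τ. Discard the option, if there is one, that defines the same partition as the first edge of τ. Choose a remaining option gy, where g ∈ F and y is a chosen upper edge, and call g⁻¹τ *incoming at y*. This segment meets J(y), and its first edge, reversed, points away from J(y). Proceed symmetrically for outgoing segments at upper edges.

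Make these choices one at a time, keeping the incoming segments at each y at least Δ from one another and from the rays at y. The rays leave J(y), so each choice excludes a number of options that is bounded independently of L. This is therefore possible for large M.

The first edges of the incoming and outgoing segments are the *ports*. The *star* of a chosen edge x is the union of the 1-neighbourhood of J(x), the incoming segments at x, and the rays at x up to and including their ports. Ports are terminal edges of the star.

Identify each outgoing port with its incoming copy. This gives a finite graph Z immersed in the rose. Call the images of the incoming segments *blocking paths*.

By construction, every leaf contains the word of a blocking path. By compactness, so does every sufficiently long leaf segment.

On the other hand, Z carries no leaf. A bi-infinite reduced path in Z passes alternately through upper and lower stars. A path between two ports of an upper star has length at least Δ and consists of at most three pieces. Each piece is contracting, lies in J(x), or has length at most n₀. By (a) and (d), this path is not expanding. Lower stars likewise exclude contracting leaves. By compactness, leaf segments in Z have bounded length.

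### A3. A finite cover

We find a finite cover V of the rose, possibly disconnected, that contains a constant-degree cover of Z and in which every leaf traverses a lifted blocking path.

Let V₀ be a finite cover of the rose of girth greater than n. Let Q consist of the vertices of Z and one extra vertex ∗. For each edge of V₀, choose independently a uniform random permutation of Q extending the partial injection that its letter defines on Z. This gives a cover V of V₀ containing the fibre product of V₀ and Z.

Fix a vertex of V and a leaf word of length n. The corresponding path uses n independent permutations. In each window of a fixed large length, it does the following with conditional probability bounded below:

1. It follows Z until the required edge is missing.
2. It moves to ∗ and waits there.
3. It re-enters Z so as to traverse a blocking path.

The last move is available because a blocking path, extended backward along the leaf word, leaves Z after boundedly many steps.

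So the probability of avoiding all blocking paths is exponentially small in n. By (b), each such event shares permutations with only polynomially many others. For large n, the Lovász local lemma gives the required V.

### A4. Regluing

Identify the universal cover of each component of V with T₀. The lifted stars specify upper and lower edges x whose subtrees J(x) have disjoint 1-neighbourhoods. Replace each such neighbourhood by a single edge x, attaching each departing edge to the side of x into which it points. Call the other edges *level*.

We obtain a tree in which the edges leaving any vertex label a partition of ∂F into at least three clopen sets. It has two further properties:

- Every leaf crosses an upper or lower edge, by A3.
- After an expanding leaf crosses a lower edge, in either direction, its next non-level edge is upper and occurs within bounded distance. This follows from A2. The symmetric statement holds for contracting leaves.

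Take the disjoint union of the finite quotient graphs. For each letter it has equally many upper and lower edges. Cut these edges at their midpoints, and join each upper half-edge to a lower half-edge with the inverse letter. Call the result Γ.

Choose a lift of the partition at each vertex of Γ. Each oriented edge of Γ then determines a unique element of G matching its two labels. This element has height 0 or ±2L.

For a component of Γ, developing gives a homomorphism from its fundamental group H to G. It also gives an equivariant map o from the vertices of its universal cover Θ to G. The edges at each vertex w label a partition of ∂F, which is the o(w)-translate of a chosen partition. Define the height of w to be χ(o(w)). Labels decrease strictly along reduced paths, so H → G is injective.

Suppose that an expanding leaf crosses every edge of a bi-infinite geodesic in Θ. By the two properties above, height increases linearly along one end of this geodesic. For a contracting leaf, it decreases linearly along one end.

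### A5. The subgroup H is quasiconvex

Suppose not. Then there are segments of Θ whose images stray arbitrarily far from geodesics γ_n in G joining their endpoints. Translate a farthest vertex to a fixed vertex w₀ and pass to a subsequence. The γ_n converge to a point z ∈ ∂G, and the segments converge to a geodesic (w_j) of Θ. For each j and all large n,

d(o(w_j),γ_n) ≤ d(o(w₀),γ_n). (∗)

Up to translation there are finitely many labels, and each contains two points with distinct images under ι. So the last label of the nth segment contains a point whose image tends to z. By nesting and compactness, the intersection of the forward labels of (w_j) contains a point mapping to z. The same holds backward.

These two points form a leaf crossing every edge of (w_j). Say it is expanding, the other case being symmetric. Then one end of (o(w_j)) is a quasigeodesic ray on which χ → +∞. Since χ → −∞ along rays to z, this ray converges to a point other than z. That contradicts (∗) far along the ray.

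### A6. The wall

Fix ξ₁,ξ₂,ξ₃ ∈ ∂F spanning a tripod centred at 1. Following labels assigns an end of Θ to each point of ∂F. Let p(g) be the median of the ends assigned to gξ₁, gξ₂ and gξ₃.

If p(g) is an end, then heights tend to +∞ or −∞ along it. Otherwise infinitely many strictly nested halfspaces of one tree T_n would contain the same two distinct points. So p(g) always has a height η(g) ∈ ℤ∪{±∞}. The set

U = {g ∈ G : η(g) < χ(g)}

is H-invariant.

For an oriented edge x of Θ, put κ_x(g) = 1 if its label contains at least two of the points gξ_i, and κ_x(g) = 0 otherwise. Say that x *spans* n if it goes from height less than n to height at least n. For s a basis letter or t,

1_U(gs) − 1_U(g) = [s = t and η(g) = χ(g)] − Σ_{x spans χ(gs)} (κ_x(gs) − κ_x(g)).

Here the bracket is 1 if its condition holds and 0 otherwise. The sum counts crossings of height χ(gs) on the path from p(g) to p(gs).

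On each T_n, the function κ_x extends continuously to ∂F as the indicator of the label of x. So each x contributes for only finitely many g.

Whether p(g) equals a given vertex depends only on the partition at that vertex. So the number of H-orbits of elements g with η(g) = χ(g), summed over the components of Γ, can be computed before regluing. It equals deg V. In particular ∂1_U is H-finite.

Consider the homomorphism

τ(g) = Σ_{Hγ∈H\G} (1_U(γg) − 1_U(γ)),

summed over the components of Γ. The contributions of upward edges with inverse letters cancel, because reversing x replaces κ_x by 1−κ_x. Therefore τ = (deg V)χ.

The number |τ(g)| is at most a constant times the number of translates of the walls ∂1_U that separate 1 from g. So cell stabilizers of the dual complex lie in F. By A5 and (T4), G is cubulated.

### A7. Hyperbolic fibres

The proof of (T6) in [DKM] uses the wall construction, through [DK], at one step of an induction. There H is torsion-free and has an invariant free factor system. The hyperbolic group H⋊ℤ is hyperbolic relative to the mapping tori of the factors, and these are already known to be cubulated.

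The proof of Proposition 5 supplies this step. In this situation H/M is virtually free, so its one appeal to (T6) is covered by A1–A6 and (T1). ∎
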